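# Hydrodynamic limit of multi-chain driven diffusive models beyond shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** The hydrodynamic description of shocks in the multi-chain exclusion models of Popkov and Salerno has rested on a mean-field closure and on simulations. We prove such a limit from the stochastic dynamics, with no added viscosity. For two chains at maximal interaction and piecewise constant data of low density, the densities converge to the solution of the 2×2 hyperbolic system. This includes shocks, contact discontinuities, their collisions, and rarefaction fans. For any number of chains, with concave flux and rare exchanges between chains, we obtain the entropy solution for general initial profiles. An exact example shows that the mean-field viscosity can give a wrong boundary condition.

## I. Introduction

On large scales a driven lattice gas is expected to obey conservation laws. Once shocks form, these laws have many weak solutions, and one must find out which of them the particles follow. Popkov and Salerno [1], extending Ref. [2], introduced interacting parallel exclusion processes and proposed a selecting viscosity matrix for them. They obtained it by factorizing correlations and tested it numerically. Later work on reflections and steady-state selection with several species [3–5] also takes the hydrodynamic description of shocks as an input.

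Rigorous results are narrower. The relative entropy method covers these models only while the solution is smooth [6]. Beyond shocks, one approach requires attractiveness [7]. It has reached multilane models whose lanes interact only by exchanging particles [8]. Another adds symmetric stirring at a rate that diverges with the system size [9,10]. For two conservation laws it shows that limit points are entropy solutions, without identifying them [9]. The limit beyond shocks for unmodified non-attractive dynamics is still listed as unproved in Ref. [11].

This paper has two aims. The first is to prove that limit for the two-chain model of Ref. [1] at maximal interaction, and for many chains with rare exchanges. To my knowledge the two-chain theorem is the first derivation of shocks for a coupled system from a non-attractive lattice gas without added stirring. The second aim is to see what survives of the proposed boundary description. We derive a boundary inequality that involves no viscosity, and show that the viscosity of Ref. [1] is not exact.

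The main tool is a conditional entropy with configuration-dependent weights. It yields a measure-valued solution obeying Tartar's commutation relation [12]. Several ingredients come from earlier work. Microscopic entropy fluxes appear in Varadhan's analysis of the exclusion process [13]. Our scalar uniqueness argument is adapted from De Lellis, Otto and Westdickenberg [14]. Comparing with the two sides of a shock by relative entropy follows Leger and Vasseur [15], although their trace hypothesis is unavailable here. The two-block estimate and the use of a mobile vacancy follow Ref. [16].

## II. The model

The chains $m=1,\dots,M$ form a connected undirected graph in which each has $S$ neighbours, written $l\sim m$. A configuration consists of columns $\eta_k\in\{0,1\}^M$, $k=1,\dots,N$. If $(\eta_k,\eta_{k+1})=(a,b)$, a particle hops along chain $m$ at rate

$$r_m(a,b)=a_m(1-b_m)\Big[1+\frac{\beta-1}{2S}\sum_{l\sim m}(a_l+b_l)\Big].\tag{1}$$

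We write $(a',b')$ for the pair with its $m$-th entries exchanged. Throughout, either $\beta>0$, or $\beta=0$ and $M=2$.

*i) Product measures.* Put $\Psi(a)=-1+\sum_m a_m+\frac{\beta-1}{2S}\sum_m\sum_{l\sim m}a_ma_l$. Then

$$\sum_m\big[r_m(a',b')-r_m(a,b)\big]=\Psi(b)-\Psi(a).\tag{2}$$

Thus the Bernoulli law $\nu_u$ with densities $u=(\rho_1,\dots,\rho_M)$ is stationary in the bulk. Its flux is $j_m(u)=\rho_m(1-\rho_m)\partial_m\Psi(u)$.

*ii) Entropy.* Let $\lambda_m(u)=\log[\rho_m/(1-\rho_m)]$. For a column law $p$ and a reference $v\in(0,1)^M$, define

$$s_v(p)=\sum_ap(a)\log\frac{p(a)}{\nu_v(a)},\qquad q_v(\nu_u)=(\lambda(u)-\lambda(v))\cdot j(u)-\Psi(u)+\Psi(v).$$

We identify $u$ with $\nu_u$. Changing $v$ adds $\mathbf a\cdot u$ to $s_v$ and $\mathbf a\cdot j$ to $q_v$, up to constants, and every vector $\mathbf a$ occurs.

*Case $M=2$, $\beta=0$.* Let $\emptyset$ be the empty column and put $\phi=p(\emptyset)$, so that $\phi(u)=(1-\rho_1)(1-\rho_2)$. Put also $R=\rho_1+\rho_2$ and $K(a|b)=a\log(a/b)-a+b$. Then

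$$j=\phi u,\qquad q_v=\phi s_v-K(\phi|\phi(v)).\tag{3}$$

Since some rates vanish, we must also allow *frozen* laws, meaning all $p$ with $\phi=0$. For them $u$ is the mean of $p$, and (3) defines $j$ and $q_v$. Let $\mathcal S$ be the set of product laws, together with the frozen laws when $\beta=0$.

The system $u_t+(\phi u)_x=0$ is of Keyfitz–Kranzer type [17]; its two wave families were noted in Ref. [3]. Given Riemann data $u_-,u_+$ with $\phi\ge3/4$, let $u_*$ be the multiple of $u_-$ with $\phi(u_*)=\phi(u_+)$. The solution joins $u_-$ to $u_*$ by a shock if $\phi(u_*)<\phi(u_-)$, and otherwise by a fan along the same ray. A faster contact discontinuity, of speed $\phi(u_+)$, joins $u_*$ to $u_+$.

*Case of rare exchanges.* In this variant, the entries of a column on two neighbouring chains are also exchanged at rate $\omega_N\le1$, with $N\omega_N\to\infty$.

As in Refs. [1,3], the entry and exit rates are the averages of (1) over an outside column of law $\nu_{u_L}$ or $\nu_{u_R}$. Time is speeded up by $N$. Initially all sites are independent, with means given by the cell averages of a measurable profile $u_0$ with values in a compact subset of $(0,1)^M$. The law of the process is $\mathbb P$.

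The height $H_k\in\mathbb Z^M$ is $\sum_{i<k}\eta_i$ minus the vector counting the particles that have entered. Set $h^N(t,x)=H_{\lceil Nx\rceil}/N$. With exchanges we use only the mean of its components. We say that $h^N\to h$ *exponentially* if $\mathbb P(\sup|h^N-h|>\delta)$ decays exponentially in $N$ for every $\delta>0$.

## III. Hydrodynamic limit

The equation proposed in Ref. [1] is

$$\partial_t\rho_m+\partial_xj_m=\varepsilon\,\partial_x\big(\partial_m\Psi\;\partial_x\rho_m\big),\qquad\varepsilon\to0.\tag{4}$$

We reach the inviscid equation directly.

**Theorem 1.** *Let $M=2$ and $\beta=0$, with no exchanges. Let $u_0$ be piecewise constant with finitely many jumps, satisfy $\phi(u_0)\ge3/4$, and equal $u_L,u_R$ near the ends. Construct $U$ by solving the Riemann problem at each jump and at each later collision of discontinuities. Suppose that up to time $T$ no wave reaches an end and no fan collides with another wave. Then $h^N$ converges exponentially on $[0,T]\times[0,1]$ to the function with $h_x=U$, $h_t=-j(U)$ and $h(0,0)=0$.*

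**Theorem 2.** *Consider any $M\ge2$ with rare exchanges and $1/2\le\beta\le2$. Put $f(\rho)=\rho(1-\rho)(1+(\beta-1)\rho)$ and $V=\max_{[0,1]}|f'|$. In the triangle $Vt\le x\le1-Vt$, the mean height converges exponentially to the height function of the Kruzhkov solution of $\rho_t+f(\rho)_x=0$. Its initial datum is the mean of the components of $u_0$.*

Taking the chain length to be a large multiple of $N$, Theorem 2 covers any bounded space-time region of the Cauchy problem.

Call a Lipschitz function $h$ a *limit profile* if, along a subsequence, there are events $\mathcal A_N$ with $\mathbb P(\mathcal A_N)\ge e^{-o(N)}$ on which $h^N\to h$ uniformly. The jumps across a bond are dominated by a Poisson process. So for each $\epsilon>0$, outside an exponentially unlikely event, $h^N$ is within $\epsilon$ of a fixed compact set of Lipschitz functions. By a covering and diagonal argument, it suffices to identify all limit profiles. The following result holds for all the models of Sec. II.

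**Theorem 3.** *For every limit profile there are probability measures on $\mathcal S$, indexed by $(t,x)$, whose averages $F\mapsto\bar F$ satisfy*

$$h_x=\bar u,\qquad h_t=-\bar j,\qquad h(0,x)=\int_0^xu_0,\tag{5}$$

$$\iint(\varphi_t\bar s_v+\varphi_x\bar q_v)+\int\varphi(0,x)\,s_v(u_0)\,dx\ge0,\tag{6}$$

$$\overline{\rho_mq_v-j_ms_v}=\bar\rho_m\bar q_v-\bar j_m\bar s_v.\tag{7}$$

*Here $\varphi\ge0$ is Lipschitz and vanishes at time $T$. It must vanish at $x=0$ unless $v=u_L$, and at $x=1$ unless $v=u_R$. With exchanges, $v$ is taken with equal components, and the measures are carried by such states.*

At the ends, (6) is the boundary entropy condition of Dubois and LeFloch [18].

### Conditional entropy and proof of Theorem 3

Let the state $\xi$ consist of the columns and the entry counters modulo $N^2$. Let $\mathbb P'$ be the process started from the equal mixture of the initial law and the uniform law on this finite set. Define

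$$\mathbb Q=(1-N^{-1})\,\mathbb P(\cdot\,|\mathcal A_N)+N^{-1}\mathbb P'.$$

From now on $\mathbb E$ refers to $\mathbb Q$. The density $d\mathbb Q/d\mathbb P'$ lies between $1/N$ and $e^{o(N)}$. Hence the time marginals $\mu_t$ are positive and Lipschitz in $t$. A jump $e$ of original rate $Nr_e$ has a predictable intensity $N\tilde r_e$ under $\mathbb Q$, and Girsanov's formula gives

$$\mathbb E\int_0^T\sum_eK(\tilde r_e|r_e)\,dt=o(1).\tag{8}$$

Let $\mathcal F_k$ be generated by the counters and $\eta_1,\dots,\eta_k$. Under $\mu_t$, let $p_k$ and $\pi_k$ be the conditional laws of $\eta_k$ and of $(\eta_k,\eta_{k+1})$ given $\mathcal F_{k-1}$. Put $L_k=\log[p_k(\eta_k)/\nu_v(\eta_k)]$, and let $L_0$ be the log-probability of the counters. For $\mathcal F_{k-1}$-measurable weights $w_k$, with $w_0=w_1$ deterministic, set

$$\mathcal H(t)=\frac1N\sum_{k=0}^N\mathbb E[w_kL_k]=\frac1N\sum_{k=1}^N\mathbb E[w_ks_v(p_k)]+o(1).$$

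Since $\sum_a\partial_tp_k(a)=0$, we have $\mathbb E[w_k\partial_tL_k]=0$. Let $Z_e$ be the change of $\sum w_kL_k$ under the jump $e$. The inequality $\tilde rZ\le r(e^Z-1)+K(\tilde r|r)$ and (8) give

$$\mathcal H(T)-\mathcal H(0)\le\int_0^T\Big\{\frac1N\sum_k\mathbb E[\dot w_ks_v(p_k)]+\sum_e\mathbb E[r_e(e^{Z_e}-1)]\Big\}dt+o(1).\tag{9}$$

First take $w_k=1/2$ and $v=(1/2,\dots,1/2)$, so that $e^{Z_e}=\sqrt{\mu(\xi^e)/\mu(\xi)}$. Use $\sqrt{\mu\mu'}-\mu=\frac12(\mu'-\mu)-\frac12(\sqrt{\mu'}-\sqrt\mu)^2$. The linear terms telescope by (2), and we obtain

$$\int_0^T\sum_kD_k\,dt\le C,\qquad D_k=\sum_{e\text{ across }(k,k+1)}\ \sum_\xi r_e(\xi)\Big(\sqrt{\mu(\xi^e)}-\sqrt{\mu(\xi)}\Big)^2.\tag{10}$$

The analogous sum for exchanges between chains is also bounded.

Write $\approx$ for equality up to an error whose mean absolute value, averaged over $k$ and $t$, tends to zero.

**Lemma 1.** *In this averaged sense, $\pi_k$ approaches the set consisting of the laws $\nu_u\otimes\nu_u$ and, if $\beta=0$, the laws carried by pairs with no empty column and no possible jump. With exchanges, only $u$ with equal components occur.*

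*Proof.* Suppose $X_k$ is bounded and $\mathcal F_{k-1}$-measurable, and $\mathbb E[X_{k+1}|\mathcal F_{k-1}]\approx X_k$. Summing

$$\mathbb E(X_{k+1}-X_k)^2=\mathbb EX_{k+1}^2-\mathbb EX_k^2-2\mathbb E[X_k(X_{k+1}-X_k)]$$

shows that $X_{k+1}\approx X_k$.

Let $\beta>0$. By (10), $\pi_k$ is approximately invariant under exchanging the two entries of any chain, hence under exchanging the columns. The observation gives $p_{k+1}\approx p_k$, so $\pi_k\approx p_k\otimes p_k$. If $p\otimes p$ is invariant under each single-chain exchange, then $p$ is a product law. When $N\omega_N\to\infty$, the bound for exchanges forces equal components.

Let $\beta=0$. The possible jumps are the move of a single particle into an empty column and

$$(11,\emptyset)\ \to\ (10,01)\text{ or }(01,10)\ \to\ (\emptyset,11).\tag{11}$$

Each of the four jumps in (11) has rate $1/2$. These moves and their reverses permute arbitrarily any three consecutive columns of which one is empty. For example, $(\emptyset,11,10)\leftrightarrow(10,01,10)\leftrightarrow(10,\emptyset,11)$.

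The observation therefore applies to $\phi_k=p_k(\emptyset)$ and to $\pi_k(a,\emptyset)\approx p_k(a)\phi_k$. It gives $\phi_k(p_{k+1}-p_k)\approx0$. A limit with $\phi>0$ is thus $p\otimes p$, and (11) gives $p(11)p(\emptyset)=p(10)p(01)$, so $p$ is a product law. In a limit with $\phi=0$ neither column is empty, and by (11) the pairs $(10,01)$ and $(01,10)$ have probability zero. ∎

Extend functions on $\mathcal S$ continuously to all column laws. We define the measures of Theorem 3 as a subsequential Young measure limit of the laws of $p_{\lceil Nx\rceil}(t)$. Equation (5) follows from Lemma 1, (8) and concentration of the initial height. At time zero the chain rule bounds the sum of the expected entropies of the $p_k$, relative to the prescribed initial column laws, by $o(N)$. So initially $p_k$ converges to $\nu_{u_0}$ in mean.

**Lemma 2.** *Let $w_k=W^N(t,k/N,H_k/N)\in[\epsilon,1/2]$, with $\epsilon>0$ fixed. Suppose the first derivatives of $W=W^N$ are $O(1)$ and the second are $o(N)$. Suppose $W$ is independent of the height near the ends and for large heights. With exchanges, it may depend only on the total height. Then*

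$$\mathcal H(T)-\mathcal H(0)\le\frac1N\sum_k\int_0^T\mathbb E\big[(W_t-W_h\cdot j)s_v+(W_x+W_h\cdot u)q_v\big]dt+C\int_0^T(w_1+w_N)\,dt+o(1),\tag{12}$$

*where the state functions are evaluated at $p_k$ and $C$ does not depend on $W$. The term $w_1$ is absent if $v=u_L$, and $w_N$ is absent if $v=u_R$.*

*Proof.* Consider a jump across $(k,k+1)$. Among the weights, it changes only $w_{k+1}$. For $i\ge k+2$ it replaces $p_i$ by another $\mathcal F_{i-1}$-measurable law $p_i^e$. Jensen's inequality gives

$$\mathbb E\big[(p_i^e(\eta_i)/p_i(\eta_i))^{w_i}\,\big|\,\mathcal F_{i-1}\big]\le1.$$

The rate is $\mathcal F_{k+1}$-measurable. Integrating from right to left, we may therefore discard all these factors from $e^{Z_e}$ in (9).

Condition on $\mathcal F_{k-1}$. Write $w=w_k$ and $w_{k+1}=w+\Delta(a)$, so that $N\Delta(a)=W_x+W_h\cdot a+o(1)$. Write $\pi=\pi_k(a,b)$, $\pi'=\pi_k(a',b')$ and $G(a,b)=\Delta(a)\log[\pi_k(b|a)/\nu_v(b)]$. The bond contributes at most

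$$\sum_{m,a,b}r_m\Big[\pi^{1-w}\pi'^{\,w}e^{G(a',b')-G(a,b)}-\pi\Big].$$

Expand the exponential. The remainder is $O(N^{-2})$, since the positive powers of $\pi$ and $\pi'$ absorb the logarithms. Because $\pi^{1-w}\pi'^{\,w}-\pi\le w(\pi'-\pi)$, identity (2) bounds the zeroth-order term by $w_k\mathbb E[\Psi(\eta_{k+1})-\Psi(\eta_k)|\mathcal F_{k-1}]$.

Now sum by parts, using $\tilde\Psi=\Psi-\Psi(v)$. This leaves the boundary term $w_N\tilde\Psi(\eta_N)-w_1\tilde\Psi(\eta_1)$ and, for each bond,

$$\Gamma=\sum_{m,a,b}r_m\pi^{1-w}\pi'^{\,w}[G(a',b')-G(a,b)]-\sum_{a,b}\pi\,\Delta(a)\tilde\Psi(b).$$

The quantity $N\Gamma$ is uniformly continuous in $\pi_k$, so Lemma 1 applies. For $\pi_k=\nu_u\otimes\nu_u$ we have $\pi'=\pi$, and by (2) the first sum is the mean of $G(a,b)(\Psi(b)-\Psi(a))$. Since $\mathrm{Cov}_{\nu_u}(a_m,\Psi)=j_m$, this gives

$$N\Gamma=(W_x+W_h\cdot u)q_v-(W_h\cdot j)s_v+o(1).$$

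In the frozen case the first sum vanishes and $\Psi(b)=0$, which gives the same formula. Exchanges between chains have only a zeroth-order term, which is nonpositive.

For entry jumps, combine $L_0$ and $L_1$ and discard the later factors as before. With $\mu^1$ the law of $\eta_1$ and $r_m^L$ the entry rate, their contribution is at most

$$w_1\sum_{m,b}r_m^L(b)\big[\mu^1(b')\nu_v(b)/\nu_v(b')-\mu^1(b)\big]\le Cw_1.$$

If $v=u_L$, applying (2) under $\nu_v\otimes\mu^1$ shows that this sum equals $w_1\mathbb E\tilde\Psi(\eta_1)$. It cancels the boundary term. Exit jumps are treated in the same way with $p_N\otimes\nu_v$. ∎

To get (6), take $W=\epsilon+\varphi$ with $\varphi$ smooth and small, let $N\to\infty$ and then $\epsilon\to0$. Scaling and approximation give all the stated test functions.

To get (7), let $h^{(N)}$ be $h$ mollified at scale $N^{-3/4}$, and take

$$W(t,x,z)=2\epsilon\pm\varphi(t,x)\,\Theta\big(z-h^{(N)}(t,x)\big).$$

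Here $\varphi$ and $\Theta$ are smooth with compact support, $|\varphi\Theta|\le\epsilon$, and $\Theta(z)=z_m$ near zero. With exchanges, use the mean height in place of $z_m$. By (5), the limit of (12) is

$$\Big|\iint\varphi\,\overline{(\rho_m-\bar\rho_m)q_v-(j_m-\bar j_m)s_v}\Big|\le C\epsilon.$$

Letting $\epsilon\to0$ proves Theorem 3. ∎

### Many chains: proof of Theorem 2

Let $g$ be the limiting mean height, and normalize $s_v,q_v$ per chain. Then $q_v'=s_v'f'$, and $f$ is concave for $1/2\le\beta\le2$. Chebyshev's integral inequality gives

$$(\rho-v)q_v-(f(\rho)-f(v))s_v\le0.\tag{13}$$

By Jensen's inequality $g_t+f(g_x)\ge0$ almost everywhere. This survives mollification, so $g$ is a viscosity supersolution.

Suppose $\psi$ is smooth and $g-\psi$ has a strict local maximum, equal to zero, at a point where $\psi_t+f(\psi_x)=\delta>0$. Let $v\in[0,1]$ be the value of $\psi_x$ there, and put $\varphi=(g-\psi+\epsilon)_+$ near that point. On the shrinking set $\{\varphi>0\}$,

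$$\varphi_x=\bar\rho-v+o(1),\qquad\varphi_t=f(v)-\bar f-\delta+o(1),$$

and both derivatives have mean zero.

The mean of $\overline{|\rho-v|}$ over this set tends to zero. For $v\in\{0,1\}$ this follows from the first identity. Otherwise (6), (7) and (13) show that the mean of $\delta\bar s_v$ is $o(1)$. The second identity now forces $\delta=0$, a contradiction.

Thus $g$ is a viscosity solution of $g_t+f(g_x)=0$. Such a solution is determined in the triangle of dependence by its initial datum [19], and its derivative is the Kruzhkov solution [14,20]. ∎

### Two chains: contacts and fans

We turn to Theorem 1. Number the particles from left to right by the total height $Y_k=H_{k,1}+H_{k,2}$. Interpolate $H_{k,1}$ linearly as a function of the label $n=Y_k$. Consider its values on a grid with label spacing $\lfloor N^{1/3}\rfloor$ and time spacing $N^{-1/4}$. On $\mathcal A_N$ this array has $\exp O(N^{11/12}\log N)$ possible values. We may therefore shrink $\mathcal A_N$ so that **the array is deterministic**, and then apply Theorem 3.

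Let $t_0$ be the last time up to which the Young measure is concentrated at $U$, and suppose $t_0<T$. Then (6) holds from time $t_0$ with datum $U(t_0)$. Since $K(\phi|\phi(v))\le s_v$, equation (3) gives $|q_v|\le s_v$. Constant states therefore persist in cones of speed one, also next to a matching reservoir. It remains to extend the agreement for a short time near each fan and each jump.

Move the origin to a jump $u_-,u_+$, and let $T$ now denote a short time. The state is $u_\pm$ for $\pm x>t$. Let $y(t,x)$ be the limiting total height, with $y(0,0)=0$. For $v=u_-,u_*,u_+$ use the subscripts $-,*,+$, and put $c_v=\phi(v)$ and $K_v=K(\phi|c_v)$. By (3) and (7),

$$\overline{R\phi}\,\bar s_v-\bar R\,\bar q_v=\overline{RK_v}\ge0.\tag{14}$$

*Contact.* Test (6) for $v=u_+$ with $(T-t)\max(y,0)$, cut off on the right where $\bar s_+=0$. By (14), the state is $u_+$ on $\{y>0\}$. Equation (5) then identifies this set as $\{x>c_*t\}$. There $q_*=c_*s_*$. Hence the pair $(\bar s_*,\bar q_*)$ still satisfies (6) after being set to zero for $x>c_*t$, and we do so from now on.

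*Fan.* Suppose $c_*\ge c_-$. Let $\tilde u$ consist of $u_-$, the fan and $u_*$. From (5) and (6), the usual relative entropy computation [20] gives

$$\partial_t\bar s_{\tilde u}+\partial_x\bar q_{\tilde u}\le-\partial_x\lambda(\tilde u)\cdot\big[\bar j-j(\tilde u)-Dj(\tilde u)(\bar u-\tilde u)\big].\tag{15}$$

In the fan, $-\partial_x\lambda$ is a positive multiple of the vector with components $1/(1-\tilde\rho_m)$. Put $\Sigma=\sum_m1/(1-\tilde\rho_m)\le8/3$ and $z=\sum_m(1-\rho_m)/(1-\tilde\rho_m)\in[0,\Sigma]$. On all of $\mathcal S$,

$$\sum_m\frac{j_m}{1-\tilde\rho_m}=\phi\,(\Sigma-z)\le\phi(\tilde u)\,\frac{z^2(\Sigma-z)}4,$$

with equality at $\tilde u$. The cubic $z^2(\Sigma-z)$ minus its tangent at $z=2$ equals $-(z-2)^2(z+4-\Sigma)\le0$. So the right side of (15) is nonpositive, and the state is $\tilde u$ for $x<c_*t$. The same argument continues a fan already present at time $t_0$.

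### Two chains: shocks

Now let $c_*<c_-$. Write $u_-=R(u_-)(\theta,1-\theta)$, and let $d=\rho_1-\theta R$ measure the deviation from this composition. Define

$$\mathcal E=s_-q_*-s_*q_-=s_*K_--s_-K_*.$$

**Lemma 3.** *There is a constant $\zeta$ with the following property. For each $\delta'>0$ there are $\delta>0$ and a continuous $\chi\ge0$, supported in $\{\phi\ge\delta,\ |d|\ge\delta\}$, such that on $\mathcal S$*

$$\mathcal E\le\zeta\,dK_-+\delta's_-+\chi RK_-.$$

*Proof.* Let $v(c)$ be the point on the ray of $u_-$ with $\phi=c$, and put $\tau(c)=1/R(v(c))$. With $\gamma=\theta(1-\theta)\le1/4$ and $\varsigma=\sqrt{1-4\gamma(1-z)}\ge\sqrt z$,

$$\tau(z)=\frac1{1-z}-\frac{2\gamma}{1+\varsigma},\qquad\tau''(z)=\frac2{(1-z)^3}-\frac{8\gamma^3(1+3\varsigma)}{\varsigma^3(1+\varsigma)^3}\ge F(z):=2+6z-\frac{z^{-3/2}}8.$$

Fix a state with $d=0$. We show that $s_{v(c)}/K(\phi|c)$ is nondecreasing for $c\ge3/4$, which gives $\mathcal E\le0$. Since $c\,\partial_cs_{v(c)}=R\tau(c)-1$ and $c\,\partial_cK=c-\phi$, we need

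$$(R\tau(c)-1)K(\phi|c)-(c-\phi)s_{v(c)}\ge0.\tag{16}$$

For a product state with $R>0$, the left side equals

$$R\,(c-\phi)\int_\phi^c(\hat\tau(z)-\tau(z))\,\frac{dz}z,$$

where $\hat\tau$ is the chord of $\tau$ between $\phi$ and $c$. If $\phi\ge c$, convexity of $\tau$ on $[3/4,1)$ settles the sign.

If $\phi<c$, the integral equals $\int_\phi^c\tau''G_\phi$, where

$$G_0(z)=z\log\frac cz,\qquad G_\phi(z)=G_0(z)-G_0(\phi)\frac{c-z}{c-\phi}.$$

Extend $G_\phi$ by zero to $[0,\phi]$. The ratio $G_\phi/G_0$ is nondecreasing because $G_0$ is concave, and $F$ is increasing. By Chebyshev's inequality it suffices to note that

$$\int_0^cFG_0=\frac{c^2}2+\frac{2c^3}3-\frac{\sqrt c}2>0\qquad(c\ge3/4).$$

The case $R=0$ follows by continuity.

For frozen states, replace $s_v$ by the larger linear function $-\sum_ap(a)\log\nu_v(a)$. This increases $\mathcal E$ and makes it linear in $p$. When $d=0$, the new $s_{v(c)}$ is at most $R\log(2\tau(c))-\log c$. Now $R\ge1$ and $\tau(c)\ge2+\sqrt3$, so $R(\tau-\log2\tau)>1+\log(4/3)$. This is (16). Linear programming duality then gives $\zeta$ with $\mathcal E\le\zeta dK_-$ for all frozen states.

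Thus $\mathcal E-\zeta dK_-\le0$ on $\{d=0\}\cup\{\phi=0\}$. At $u_-$, Cauchy–Schwarz shows that the ratio of the Hessians of $K_-$ and $s_-$ is largest along the ray. Hence $\mathcal E-\zeta dK_-\le o(1)s_-$ as $u\to u_-$. It follows that $\mathcal E-\zeta dK_-\le\delta's_-$ on a neighbourhood of $\{d=0\}\cup\{\phi=0\}$. Outside that neighbourhood $R\ge|d|$ is bounded below, and $\mathcal E-\zeta dK_-\le CK_-$. ∎

*Particle coordinates.* The map $(t,x)\mapsto(t,y)$ sends $\bar R\,dt\,dx$ to $dt\,dy$. For a state function with $|F|\le CR$, write $[F]=\bar F/\bar R$, regarded as a function of $(t,y)$. By the continuity equation, a Lipschitz function $g$ has time derivative $(g_t\bar R+g_x\overline{R\phi})/\bar R$ at fixed $y$. Only labels in $\mathcal Y=(y(0,-2T),0)$ matter, and they stay away from the ends.

Subtracting (7) for two references gives $\bar R\,\overline{\phi d}=\overline{R\phi}\,\bar d$. So the height associated with $d$ is constant in time at fixed $y$. It is initially constant for $y<0$. Therefore $\bar d=\overline{\phi d}=0$ for $x<c_*t$, and (7) yields there

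$$\overline{dK_-}=0,\qquad\bar s_-\bar q_*-\bar s_*\bar q_-=\bar{\mathcal E}\le\delta'\bar s_-+\overline{\chi RK_-}.\tag{17}$$

*A test function.* Put

$$\alpha(t,x)=\int_{-\infty}^x\bar s_-\,dx',\qquad\Lambda(t,y)=\int_0^t[RK_-]\,dt',$$

where $\bar s_-$ is extended by zero on the left. We construct Lipschitz approximations of $\Lambda$.

Extend $\bar s_-$ to negative times by its initial value, with zero flux. Mollify $(\bar s_-,\bar q_-)$ using only earlier times and smaller $x$. This gives $(s^\epsilon,q^\epsilon)$ with $\sigma^\epsilon=-(s^\epsilon_t+q^\epsilon_x)\ge0$. Let $\iota_n$ be smooth and nondecreasing, equal to zero on $(-\infty,0]$ and to one on $[1/n,\infty)$. Define

$$\hat\alpha=\int_{-\infty}^xs^\epsilon\,dx'+\mathcal M(t,y(t,x)),\qquad\mathcal M(t,z)=\int_0^t\!\!\int\iota_n\big(z-y(t',x')\big)\,\sigma^\epsilon\,dx'dt'.$$

Then

$$\hat\alpha_x=s^\epsilon+\mathcal M_z\bar R,\qquad\hat\alpha_t=-q^\epsilon-\mathcal M_z\overline{R\phi}-e_n,\qquad e_n=\int_{-\infty}^x\sigma^\epsilon\,dx'-\mathcal M_t.$$

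Here $\mathcal M_z\ge0$ and $e_n\ge0$, and $e_n\to0$ wherever $y_x>0$. Let $n\to\infty$ and then $\epsilon\to0$. By (14),

$$\hat\alpha_t\bar s_*+\hat\alpha_x\bar q_*\le s^\epsilon\bar q_*-q^\epsilon\bar s_*,\qquad\hat\alpha_t\bar R+\hat\alpha_x\overline{R\phi}\to\overline{RK_-}\ \text{ in }L^1.\tag{18}$$

The second relation shows that $\hat\alpha\to\Lambda$ in $L^1((0,T)\times\mathcal Y)$. Consequently $\Lambda\ge\alpha$, and $\Lambda$ is nondecreasing in $y$. For $w>0$, the layer

$$\mathcal U_w=\{\Lambda\le w\}=\{(t,y):t\le t_w(y)\}$$

is thus bounded by a monotone graph, which has measure zero.

Test (6) for $u_*$ with $(T-t)\min(\hat\alpha/w,1)$. The initial term vanishes. Use (17), (18) and $\int_{\{\hat\alpha<w\}}s^\epsilon dx\le w$ to obtain

$$\iint\min(\alpha/w,1)\,\bar s_*\,dt\,dx\le\delta'T^2+\frac Tw\iint_{\mathcal U_w}[\chi RK_-]\,dt\,dy.\tag{19}$$

The last term represents oscillations of composition that the front might create. The particle dynamics excludes them.

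**Lemma 4.** $\displaystyle\liminf_{w\to0}\frac1w\iint_{\mathcal U_w}[\chi RK_-]=0.$

Granting this, let $w\to0$ and then $\delta'\to0$ in (19). We find $\bar s_*=0$ wherever $\alpha>0$. At almost every time the state is therefore $u_-$ up to some point, and $u_*$ from there to the contact. Conservation of mass puts that point at the Rankine–Hugoniot position. The agreement with $U$ extends beyond $t_0$, which proves Theorem 1.

### Proof of Lemma 4

Constants may now depend on $\delta$ and $\chi$. Let $\Xi_n$ interpolate $d(H_k)$ linearly as a function of $n=Y_k$, so that $|\Xi_{n+1}-\Xi_n|\le1$. Sets of labels are measured by their cardinality divided by $N$. We use four estimates.

*(a) Composition changes slowly.* In the bulk only the jumps (11) change $\Xi$, each changing one value by $\pm1/2$. For deterministic step functions $\psi_n(t)$ with $|\psi|\le N^{1/4}$, supported on bulk labels, put

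$$\mathcal I(\psi)=N^{-3/2}\sum_n\int\psi_n\,d\Xi_n,\qquad\|\psi\|^2=N^{-1}\sum_n\int\psi_n^2\,dt.$$

We claim

$$\mathbb P\big(\mathcal I(\psi)>C(1+\|\psi\|^2)\big)\le e^{-N}.\tag{20}$$

Apply the Feynman–Kac formula in $L^2$ of counting measure. For a unit vector $g$, identity (2) bounds the quadratic form of the unaccelerated generator by $C-\frac12\sum_kD_k$, with $g$ in place of $\sqrt\mu$. For each quadruple of configurations (11), the first-order term of the exponential tilt is

$$\frac{\psi_n}{4\sqrt N}\,(g_{11,\emptyset}-g_{\emptyset,11})(g_{10,01}-g_{01,10}).$$

The Dirichlet form absorbs these terms. The higher-order terms total at most $C\sum_n\psi_n^2/N$. Since there are $e^{O(N)}$ states, $\log\mathbb E_{\mathbb P}e^{N\mathcal I}\le CN(1+\|\psi\|^2)$, and (20) follows.

Fix $t$ and apply (20) with $\psi=\pm N^{1/8}$ between $t$ and the nearest grid time. Choose the signs constant on grid cells; there are $e^{o(N)}$ choices. With $\mathbb Q$-probability tending to one, $\Xi_n(t)$ then differs from its deterministic grid value by $O(N^{3/8})$ on average over $n$.

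For fixed $\kappa>0$, take a multiple $\ell\sim\kappa\sqrt N$ of the grid spacing and set

$$\vartheta_n=(\Xi_{n+\ell}-\Xi_n)/\ell.$$

Let $\hat\vartheta$ be the deterministic version formed from the grid values. We have shown that $\vartheta-\hat\vartheta\to0$ in mean over labels and time.

*(b) The coarse composition is small in the layer.* We claim

$$\limsup_N\iint_{\mathcal U_w}\hat\vartheta^2\le Cw.\tag{21}$$

Let $g$ be the backward moving average of $\hat\vartheta\mathbf 1_{\mathcal U_w}$ over $\ell$ labels. It is deterministic and slowly varying. Up to $o(1)$, the integral in (21) equals $N^{-1}\sum_k\int\mathbb E[g_{Y_k}d(p_k)]dt$. Cauchy–Schwarz with weight $R(p_k)$ therefore bounds its upper limit by $\iint_{\mathcal U_w}[d^2/R]$. Pinsker's inequality and $|d|\le R$ give $d^2/R\le Cs_-$. Since $\alpha\le w$ in the layer, (21) follows.

*(c) The coarse composition detects the local one.* We claim

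$$\limsup_N\frac1N\sum_k\int\mathbb Q\big(\phi_k\ge\delta,\ |d(p_k)|\ge\delta,\ |\hat\vartheta_{Y_k}|\le\delta/8\big)\,dt\le C\kappa^2.\tag{22}$$

Let $n_0=\lceil4\ell/\delta\rceil$, and divide the $n_0$ columns starting at $k$ into blocks of fixed length $n_1$. Choose a block beyond the second. Let $X$ be $d(p_k)$ minus the average of $d(\eta_\cdot)$ over that block.

Take $i$ in the first block and $i'$ in the chosen one. If column $i+1$ is empty, we can exchange columns $i$ and $i'$ by carrying the empty column there and back. By Cauchy–Schwarz along this path, the squared Hellinger cost of the exchange is at most

$$\mathcal D=Cn_0\sum_{z=k}^{k+n_0}D_z.$$

The exchange changes $X$ by $O(1/n_1)$. Hence, with $I_i=\mathbf 1\{\eta_{i+1}=\emptyset\}$,

$$\mathbb E\big[XI_i\,(d(\eta_i)-d(\eta_{i'}))\big]\le C\sqrt{\mathcal D}\,\big(\mathbb E[X^2I_i]+1/n_1\big)^{1/2}+C/n_1.$$

Average over $i$ and $i'$. By Lemma 1 and orthogonality of martingale differences, the averages of $I_i$ and $I_id(\eta_i)$ may be replaced by $\phi_k$ and $\phi_kd(p_k)$. The averaged error is $O(n_1^{-1/2})+o(1)$. We get $\mathbb E[\phi_kX^2]\le C\mathcal D$ up to such errors. By (10), the average of $\mathcal D$ over $k$ and $t$ is $O(\kappa^2)$.

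Let $n_1\to\infty$ after $N$. By Markov's inequality, on $\{\phi_k\ge\delta\}$ and outside an event of average probability $C\kappa^2$,

$$\Big|\sum_{z=k}^{k+i-1}d(\eta_z)-i\,d(p_k)\Big|\le\frac{\delta\ell}8\qquad\text{for all }i\le n_0.$$

If $|d(p_k)|\ge\delta$, these columns contain more than $\ell$ particles. The first $\ell$ of them occupy at least $\ell/2$ columns, so $|\vartheta_{Y_k}|\ge\delta/4$.

Finally, a column with $R(p_k)\ge\delta$ is occupied with conditional probability at least $\delta/2$. The number of such columns sharing one value of $Y_k$ thus has geometric tails. So (a) lets us replace $\vartheta$ by $\hat\vartheta$, which proves (22).

*(d) Few labels carry little entropy flux.* Let $\mathcal B^N\subset\mathcal Y$ be deterministic unions of grid cells whose indicators converge weakly to $b$. Let $G^N$ be a primitive of $\mathbf 1_{\mathcal B^N}-b$, mollified at scale $N^{-3/4}$, so that $G^N\to0$ uniformly.

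Use Lemma 2 with $v=u_-$ and $W=2\epsilon\pm\varphi(t,y)G^N(y)$, inserting fixed cutoffs away from the region considered. By (3), the integrand in (12) is $\mp\varphi\,(G^N)'RK_-+o(1)$. Its integral therefore tends to zero. Since $RK_-\le CR$, mollification errors that are small in $L^1(dy)$ are negligible. It follows that the contribution of the labels in $\mathcal B^N$ to $\iint_{\mathcal U_w}[RK_-]$ tends to

$$\int b(y)\,\Lambda(t_w(y),y)\,dy\le w\lim_N|\mathcal B^N|.\tag{23}$$

*Averaging over scales.* Fix $\epsilon>0$, $A>1$ and an integer $J$. For $i\le J$, put $w_i=4^{-i}$ and $\kappa_i^2=\epsilon w_i$. Let $\mathcal B_i$ be the set of labels for which $|\hat\vartheta|>\delta/8$ at some time before $t_{w_i}$, with $\hat\vartheta$ taken at scale $\kappa_i$. We take $t_{w_i}$ constant on grid cells, which by monotonicity changes the layer by measure $o(1)$. Along a subsequence, (22) and (23) give

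$$\frac1{w_i}\iint_{\mathcal U_{w_i}}[\chi RK_-]\le C\epsilon+C\lim_N|\mathcal B_i|.\tag{24}$$

By (21), apart from a set of measure $C/A$, each label spends less than $Aw_i$ of its time in the layer with $|\hat\vartheta|>\delta/16$. Each label $y<0$ initially spends a positive time in the state $u_-$. Hence $t_{w_i}>Aw_i$ outside a set whose measure tends to zero as $i\to\infty$. Remove both exceptional sets from $\mathcal B_i$, leaving $\mathcal B_i'$.

For each label of $\mathcal B_i'$ there are two grid times, at most $2Aw_i$ apart, between which $\hat\vartheta$ changes by at least $\delta/16$. Let $g_{i,n}=\pm w_i^{-1/2}$ on that interval, with the sign of the change, and let it vanish otherwise. Put $\psi_{i,n}=g_{i,n-\ell_i}-g_{i,n}$. On $\mathcal A_N$,

$$\mathcal I(\psi_i)\ge\frac{\delta\sqrt\epsilon}{16}\,|\mathcal B_i'|-o(1).$$

The time scales are geometrically separated, so $|\langle\psi_i,\psi_{i'}\rangle|\le CA\,2^{-|i-i'|}$. Thus $\psi=J^{-1/2}\sum_{i\le J}\psi_i$ has $\|\psi\|^2\le CA$. Since $\mathbb P(\mathcal A_N)>e^{-N}$, estimate (20) forces

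$$\limsup_N\frac1J\sum_{i\le J}|\mathcal B_i'|\le\frac{CA}{\sqrt{\epsilon J}}.$$

Average (24) over $i\le J$. Letting $J\to\infty$, then $A\to\infty$ and $\epsilon\to0$, proves Lemma 4. ∎

### The mean-field viscosity at a boundary

The proofs above never use (4). The following example shows that (4) cannot serve as an exact boundary law.

Take $M=2$, $\beta=1/2$ and no exchanges. For small $\sigma>0$, put

$$u_L=(1/10,\sigma),\qquad u_R=(\rho^\circ,1),\qquad\rho^\circ=(3-\sigma)/20.$$

Chain 2 fills and stays full. Chain 1 is then a totally asymmetric exclusion process with hopping rate $1/2$, entry rate $\rho^\circ/2$ and exit rate $(1-\rho^\circ)/2$. The stationary state is exactly the product law with densities $u_R$. Its currents are $J_1=\rho^\circ(1-\rho^\circ)/2<0.064$ and $J_2=0$.

A boundary layer of (4) joining $u_L$ to this bulk state would solve

$$\partial_m\Psi\;\rho_m'=j_m(u)-J_m,\qquad u(0)=u_L,\quad u(\infty)=u_R,$$

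where $1/2\le\partial_m\Psi\le1$. Since $\rho_2'\le\rho_2$, we have $\rho_2\le1/5$ on an interval whose length diverges as $\sigma\to0$. On that interval $j_1\ge0.081>J_1$ whenever $0.1\le\rho_1\le0.9$. So for small $\sigma$, the density $\rho_1$ passes $1/2$. It cannot return, because $j_1\ge1/8>J_1$ at $\rho_1=1/2$. Hence it never approaches $\rho^\circ$, and no such layer exists.

The same argument rules out every diagonal viscosity matrix that is bounded above and below. The example uses a saturated reservoir and does not contradict the numerical agreement reported in Ref. [1] for other parameters.

## IV. Conclusion

We have derived hydrodynamic limits with shocks for multi-chain exclusion models, without attractiveness or added stirring, and with exponential concentration. For two chains at $\beta=0$ the result concerns the unmodified model and both of its conservation laws. For any number of chains with rare exchanges and concave flux, it covers general initial profiles. The entropy inequality, its boundary form and the commutation relation hold for every $M$ and every $\beta>0$.

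Two problems remain open. Without exchanges, our identification of the limit requires $M=2$, $\beta=0$, $\phi\ge3/4$ and the wave patterns of Theorem 1. At a mismatched reservoir, the boundary inequality restricts the reflected state but we have not determined it, and the last example shows that (4) does not always do so correctly.

## References

1. V. Popkov and M. Salerno, Phys. Rev. E **69**, 046103 (2004).
2. V. Popkov and G. M. Schütz, J. Stat. Phys. **112**, 523 (2003).
3. V. Popkov, J. Phys. A **37**, 1545 (2004).
4. L. Cantini and A. Zahra, arXiv:2309.06231.
5. G. M. Schütz and A. Zahra, arXiv:2605.07615.
6. H.-T. Yau, Lett. Math. Phys. **22**, 63 (1991); B. Tóth and B. Valkó, J. Stat. Phys. **112**, 497 (2003).
7. F. Rezakhanlou, Commun. Math. Phys. **140**, 417 (1991).
8. G. Amir, C. Bahadoran, O. Busani and E. Saada, arXiv:2501.19355.
9. J. Fritz and B. Tóth, Commun. Math. Phys. **249**, 1 (2004).
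10. J. Fritz and K. Nagy, ALEA **1**, 367 (2006); C. Bahadoran, J. Fritz and K. Nagy, Electron. J. Probab. **16**, 230 (2011).
11. S. Sethuraman, *Notes on Hydrodynamic Limits and Related Topics*, arXiv:2608.20252.
12. L. Tartar, in *Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV* (Pitman, 1979); R. J. DiPerna, Arch. Ration. Mech. Anal. **88**, 223 (1985).
13. S. R. S. Varadhan, Adv. Stud. Pure Math. **39**, 1 (2004).
14. C. De Lellis, F. Otto and M. Westdickenberg, Quart. Appl. Math. **62**, 687 (2004); see also E. Yu. Panov, Math. Notes **55**, 517 (1994).
15. N. Leger and A. Vasseur, Arch. Ration. Mech. Anal. **201**, 271 (2011).
16. M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Commun. Math. Phys. **118**, 31 (1988); P. Gonçalves, C. Landim and C. Toninelli, Ann. Inst. H. Poincaré Probab. Stat. **45**, 887 (2009).
17. B. L. Keyfitz and H. C. Kranzer, Arch. Ration. Mech. Anal. **72**, 219 (1980).
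18. F. Dubois and P. LeFloch, J. Differential Equations **71**, 93 (1988).
19. M. G. Crandall and P.-L. Lions, Trans. Amer. Math. Soc. **277**, 1 (1983).
20. C. M. Dafermos, *Hyperbolic Conservation Laws in Continuum Physics*, 4th ed. (Springer, 2016).
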